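\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}
\DeclareMathOperator{\sign}{sign}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}

\title{Quadratic Decision Trees for Point Configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
General position testing asks whether three of \(n\) given points in the plane are collinear. Collinearity is a quadratic condition, so the smallest algebraic decision tree model that can solve the problem is that of quadratic decision trees, which may test the sign of any polynomial of degree two in the coordinates. The known bounds in this model, \(\Omega(n\log n)\) and \(O(n^2)\), date from the 1980s.

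We prove a lower bound of \(\Omega(n^{1.84})\), which also holds for randomized trees. In this model, general position testing is thus polynomially harder than sorting, convex hulls and 3SUM.

We then show that this hardness comes entirely from precision. If the coordinates have \(B\) bits, a quadratic decision tree of depth \(O(n\log(nB))\) computes the whole order type. This is optimal for polynomially many bits, and subquadratic up to \(2^{o(n)}\) bits. For arbitrary real coordinates, \(O(n\log^3 n)\) queries suffice if we allow tests of degree four and can read the binary exponent of the area of a triangle.

Finally, for \(n\) vectors in \(\R^k\), we prove that detecting \(k\) linearly dependent vectors takes \(\Omega(n^{k-1})\) tests of degree at most \(k+1\), which is tight.
\end{abstract}

\section{Introduction}

Goodman and Pollack~\cite{GP83} proposed to regard the orientations of the triples of a planar point set as the two-dimensional counterpart of a sorted order. One of the first things we learn about sorting is how many comparisons it needs. Its counterpart is still unknown:
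\begin{quotation}
How many sign tests does it take to sort \(n\) points in the plane?
\end{quotation}

There are two reasons to ask this now. First, the answer is the cost, in the decision tree model, of building any encoding of a point configuration. Cardinal, Chan, Iacono, Langerman and Ooms~\cite{CCILO18} obtained encodings of subquadratic size with fast queries, and presented them as a step towards subquadratic decision trees. Second, the usual explanation for the lack of progress was a reduction from 3SUM~\cite{GO95}. That explanation no longer stands: 3SUM has linear decision trees of depth \(O(n\log^2 n)\)~\cite{KLM19} and truly subquadratic algorithms~\cite{AV26,CIMY26}.

The \emph{orientation} of three points \(p,q,r\in\R^2\) is the sign of
\[
\Delta(p,q,r)=
\begin{vmatrix}1&x_p&y_p\\1&x_q&y_q\\1&x_r&y_r\end{vmatrix}
=\det(p,q)+\det(q,r)+\det(r,p).
\]
For a configuration \(P=(p_1,\ldots,p_n)\) and a triple of labels \(t=(i,j,k)\), we write \(\Delta_t(P)=\Delta(p_i,p_j,p_k)\). The (labeled) \emph{order type} of \(P\) is the list of the signs of all \(\Delta_t(P)\). \emph{General position testing} (GPT) is the problem of deciding whether one of them is zero.

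Since \(\Delta_t\) is irreducible of degree two, linear tests cannot solve GPT. The next model is that of \emph{quadratic decision trees}, in which Yao proved his lower bound for convex hulls~\cite{Ya81}. Constructing the dual line arrangement gives a quadratic decision tree of depth \(O(n^2)\)~\cite{EOS86}. Subquadratic trees of constant degree have been found for points constrained to curves~\cite{BCILOS19,AES22}, but not in general; see the discussion in~\cite{CS22}.

On the other side, counting connected components gives \(\Omega(n\log n)\)~\cite{SY82,Be83}. Counting cannot give more, as there are only \(2^{O(n\log n)}\) components~\cite{Wa68,GP86}. Erickson and Seidel~\cite{ES95,Er99a} proved a bound of \(\Omega(n^2)\) for trees limited to orientation tests and certain other special tests. The case of 3SUM shows how much such a limitation can matter. It needs \(\Omega(n^2)\) linear tests on three numbers~\cite{Er99b}, yet only \(O(n\log^2n)\) linear tests on six~\cite{KLM19}. To our knowledge, nothing beyond \(\Omega(n\log n)\) was known for GPT when all quadratic tests are allowed.

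General methods for locating a point among algebraic surfaces do not settle the question either. Grigoriev~\cite{Gr00} reaches depth \(O(n\log n)\) by testing products of the \(\Delta_t\), whose degree grows with \(n\). Grimson, Heintz and Kuijpers~\cite{GHK11} save arithmetic operations for generic families of polynomials at the price of exponentially many comparisons. If the coordinates have \(B\) bits we can read them with \(O(nB)\) tests, which is of no use once \(B\ge n\).

\subsection*{Our Results}

In Section~\ref{sec:lower}, we prove that every quadratic decision tree for GPT has depth \(\Omega(n^{1.84})\). The tests may have arbitrary real coefficients and may involve all the points at once, and the tree may be randomized. The same bound follows for computing the order type, or any encoding of it.

In Section~\ref{sec:upper}, we show that the order type of points with \(B\)-bit coordinates can be computed with \(O(n\log(nB))\) quadratic tests. For inputs of polynomial length, this answers the opening question: \(\Theta(n\log n)\) tests, as for sorting numbers. It also shows that a lower bound of \(n^{1+\varepsilon}\), for trees of any degree at least two, has to use coordinates with \(2^{\Omega(n^\varepsilon)}\) bits. For arbitrary real coordinates we obtain a near-linear bound in a stronger model, where one can also ask for the order of magnitude of a determinant.

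In Section~\ref{sec:higher}, we extend the upper bounds to every dimension and prove a tight lower bound for configurations given in homogeneous coordinates.

We do not settle the complexity of GPT on real inputs for trees of arbitrary constant degree. Our upper bounds are nonuniform, and their tests involve many points at once. The model of~\cite{Ya81,SY82} allows this, but the constant-arity variant used in~\cite{BCILOS19} does not.

\section{A Lower Bound via Projective Orbits}\label{sec:lower}

We first fix the model.
\begin{definition}
A \emph{decision tree of degree \(D\)} is a finite ternary tree in which each internal node branches on the sign of a real polynomial of degree at most \(D\) in the input coordinates, and each leaf holds an answer. It is \emph{quadratic} if \(D=2\). A \emph{randomized} tree is a probability distribution on finitely many trees that answers correctly with probability at least \(2/3\) on every input. Its depth is the largest depth of those trees.
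\end{definition}

Our main result is the following.
\begin{theorem}\label{thm:lower}
Every deterministic or randomized quadratic decision tree that decides whether \(n\) points in the plane contain a collinear triple has depth \(\Omega(n^{1.84})\). This holds even if the tree only has to be correct on rational inputs.
\end{theorem}

\paragraph*{Adversary}
We use the method of collapsible triples of Erickson and Seidel~\cite{ES95}. As in~\cite{Er99b}, the hard input is chosen after the tree. Say that a polynomial \emph{separates} two inputs if its signs at those inputs differ.

\begin{observation}\label{obs:adversary}
Fix a decision problem, an input size and a finite set \(T\). Suppose that, for every finite set \(G\) of polynomials of degree at most \(D\), there are a no-instance \(P\) and yes-instances \(P_t\), \(t\in T\), such that each \(g\in G\) separates \(P\) from \(P_t\) for at most one \(t\). Then every deterministic or randomized tree of degree \(D\) for the problem has depth at least \(|T|/3\).
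\end{observation}
\begin{proof}
Let \(G\) consist of all the tests in all the trees of the distribution. For each \(t\), the answers on \(P\) and \(P_t\) differ with probability at least \(1/3\). When they differ, the path followed by \(P\) contains a test that separates \(P\) from \(P_t\). Each test does so for at most one \(t\), so the expected length of that path is at least \(|T|/3\).
\end{proof}

\paragraph*{Idea}
We start from a configuration with many collinear triples and perturb it slightly. The instance \(P_t\) will undo the perturbation of the triple \(t\). Two further steps make this work against all quadratic tests.

First, we apply a generic projective transformation. Every test that is not a linear combination of the determinants of the collinear triples is then nonzero, and does not notice a small perturbation.

Second, we give the perturbed triples areas of pairwise different orders of magnitude. A linear combination of those areas has the sign of its largest term, so it is worth no more than one orientation test. The exponent \(1.84\) comes from the number of different orders of magnitude that we can produce.

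\paragraph*{Projective Orbits}
For \(p=(x,y)\), let \(\hat p=(1,x,y)^{\mathsf T}\). Let \(A\) be a \(3\times3\) matrix with first row \(z\), and let \(L\) consist of its other two rows. It acts on points by \(A\cdot p=L\hat p/(z\hat p)\), and on configurations pointwise. We have
\begin{equation}\label{eq:projective}
\Delta(A\cdot p,A\cdot q,A\cdot r)=\frac{\det A}{(z\hat p)(z\hat q)(z\hat r)}\,\Delta(p,q,r).
\end{equation}

\begin{lemma}\label{lem:orbit}
Let \(P\) consist of \(n\) distinct points, no four of them collinear, and let \(g\) be a polynomial of degree at most two in \(2n\) variables. If the rational function \(A\mapsto g(A\cdot P)\) is identically zero, then \(g\) is a linear combination of the polynomials \(\Delta_t\), where \(t\) ranges over the collinear triples of \(P\).
\end{lemma}
\begin{proof}
Write \(q_i=L\hat p_i\) and \(z_i=z\hat p_i\). Scaling \(L\) shows that each homogeneous part of \(g\) vanishes identically on \(A\cdot P\). Hence the constant term of \(g\) is zero, and its other two parts give identities
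\begin{equation}\label{eq:poles}
\sum_i\frac{F_i(q_i)}{z_i}=0
\qquad\text{and}\qquad
\sum_i\frac{Q_i(q_i)}{z_i^2}+\sum_{i<j}\frac{F_{ij}(q_i,q_j)}{z_iz_j}=0,
\end{equation}
where the \(F_i\), \(Q_i\) and \(F_{ij}\) are the linear, quadratic and bilinear forms on \(\R^2\) that make up \(g\).

We examine the poles. Take a line with equation \(z^0\hat p=0\), and a row vector \(z'\) such that all \(z_i'=z'\hat p_i\) are nonzero. Put \(z=z^0+\varepsilon z'\). As \(\varepsilon\to0\), we have \(z_i=\varepsilon z_i'\) for the points on the line, while the other \(z_i\) have nonzero limits.

Suppose that \(p_i\) is the only point on the line. Multiplying the identities~\eqref{eq:poles} by \(\varepsilon\) and \(\varepsilon^2\) respectively, and passing to the limit, gives \(F_i(q_i)=Q_i(q_i)=0\). Since \(q_i\) is arbitrary, all \(F_i\) and \(Q_i\) are zero.

Suppose that the line contains exactly two points \(p_i\) and \(p_j\). The same limit gives \(F_{ij}(q_i,q_j)=0\). The vectors \(\hat p_i\) and \(\hat p_j\) are independent, so \(q_i\) and \(q_j\) are arbitrary and \(F_{ij}=0\).

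Suppose finally that the line contains three points, say \(p_1,p_2,p_3\), and put \(F_{31}(q_3,q_1)=F_{13}(q_1,q_3)\). After clearing denominators, the limit reads
\[
F_{12}(q_1,q_2)\,z_3'+F_{23}(q_2,q_3)\,z_1'+F_{31}(q_3,q_1)\,z_2'=0.
\]
We have \(\hat p_3=\alpha\hat p_1+\beta\hat p_2\) with \(\alpha\beta\ne0\). Thus \(q_3=\alpha q_1+\beta q_2\) and \(z_3'=\alpha z_1'+\beta z_2'\), and the equation is a polynomial identity in \(q_1,q_2,z_1',z_2'\). The coefficients of \(z_1'\) and \(z_2'\) give
\[
\alpha F_{12}(q_1,q_2)+F_{23}(q_2,\alpha q_1+\beta q_2)=0,
\qquad
\beta F_{12}(q_1,q_2)+F_{31}(\alpha q_1+\beta q_2,q_1)=0.
\]
Setting \(q_1=0\) in the first identity and \(q_2=0\) in the second shows that \(F_{23}\) and \(F_{31}\) are alternating. The two identities then reduce to \(F_{12}=F_{23}\) and \(F_{12}=F_{31}\). An alternating form on \(\R^2\) is a multiple of the determinant, so these three terms of \(g\) add up to a multiple of \(\Delta_{(1,2,3)}\).

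Every pair of points lies on exactly one line, so we have accounted for all the terms of \(g\).
\end{proof}

\paragraph*{Distinct Scales}
We need many solutions of \(u+v+w=0\) on which a second linear form takes distinct values. This is an instance of the sums-differences problem that arises in the study of Kakeya sets~\cite{KT99}. We use Ruzsa's method of taking powers of a small example with prescribed frequencies (see~\cite{Le14}). Let \(K=9^9/(2^45^5)\), and note that
\[
\frac{\ln 3^{15}}{\ln K}=\frac{16.47918\ldots}{8.95524\ldots}>1.8401.
\]

\begin{lemma}\label{lem:scales}
For every \(j\ge1\) there is a set \(S\) of at most \(K^j\) integers such that
\[
T=\{\,(u,v,w)\in S^3 : u+v+w=0\,\}
\]
has at least \(3^{15j}/(9j+1)^7\) elements, and \((u,v,w)\mapsto 2u-w\) is injective on \(T\).
\end{lemma}
\begin{proof}
Let \(S\) consist of the integers \(\sum_{i=1}^{9j}u_i7^i\) in which \(2j\) digits \(u_i\) equal \(1\), another \(2j\) equal \(-1\), and the other \(5j\) equal \(0\). Expansions in base \(7\) with digits in \(\{-3,\ldots,3\}\) are unique. Hence \(u+v+w=0\) if and only if every \((u_i,v_i,w_i)\) is one of the seven patterns
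\[
(0,0,0),\qquad \pm(0,1,-1),\qquad \pm(1,-1,0),\qquad \pm(1,0,-1).
\]
On these patterns \(2u_i-w_i\) takes the distinct values \(0,\pm1,\pm2,\pm3\). So \(2u-w\) determines the triple.

If the first pattern occurs \(3j\) times and each of the other six occurs \(j\) times, then \(u\), \(v\) and \(w\) all belong to \(S\). We now use the standard estimate~\cite[Chapter~11]{CT06}
\[
\frac{1}{(k+1)^s}\prod_{i=1}^s\Bigl(\frac{k}{k_i}\Bigr)^{k_i}
\le\binom{k}{k_1,\ldots,k_s}\le
\prod_{i=1}^s\Bigl(\frac{k}{k_i}\Bigr)^{k_i}.
\]
It gives \(|S|\le(9/2)^{4j}(9/5)^{5j}=K^j\) and \(|T|\ge3^{3j}9^{6j}/(9j+1)^7\).
\end{proof}

\paragraph*{Construction}
Let \(n\) be large. Take the largest \(j\) with \(3K^j\le n\), and the sets \(S\) and \(T\) of Lemma~\ref{lem:scales}. Then
\[
|T|=\Omega(n^{1.8401}/\log^7n)=\Omega(n^{1.84}).
\]
We place the points on the cubic curve \(\gamma(s)=(s,\,s^2-1/s)\), \(s>0\), for which
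\[
\Delta(\gamma(a),\gamma(b),\gamma(c))=(b-a)(c-a)(c-b)\Bigl(1-\frac1{abc}\Bigr).
\]
Three distinct points of the curve are collinear if and only if \(abc=1\). In particular, no four are collinear.

Fix an integer \(M>3\max_{u\in S}|u|\), and let \(\lambda\ge10\) be an integer to be chosen later. The configuration \(P^0\) consists of the points of \(\gamma\) with parameters
\[
a_u=\lambda^{4M+u},\qquad b_v=\lambda^{-M+v},\qquad c_w=\lambda^{-3M+w}\qquad(u,v,w\in S),
\]
and of \(n-3|S|\) padding points with parameters \(\lambda^{10M+1},\lambda^{10M+2},\ldots\)

Three exponents that include a padding exponent have a positive sum. A sum of three numbers from \(\{4,-1,-3\}\), with repetitions allowed, is zero only when all three appear. Three elements of \(S\) add up to less than \(M\) in absolute value. So the collinear triples of \(P^0\) are exactly the triples \((\gamma(a_u),\gamma(b_v),\gamma(c_w))\) with \((u,v,w)\in T\). We identify \(T\) with this set of triples of labels, which does not depend on \(\lambda\).

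For \(\xi>0\), let \(P'\) be obtained from \(P^0\) by moving every \(\gamma(a_u)\) down by \(\xi a_u^3\) and every \(\gamma(c_w)\) to the right by \(\xi/c_w\). For \(t=(u,v,w)\in T\), let \(P'_t\) be obtained in the same way, except that the two points \(\gamma(a_u)\) and \(\gamma(c_w)\) stay in place. Define
\[
W_t=a_u^2/c_w=\lambda^{11M+2u-w}.
\]
By Lemma~\ref{lem:scales}, the \(W_t\) are distinct powers of \(\lambda\).

\begin{lemma}\label{lem:areas}
Suppose that \(\xi a_u\le1/10\) for all \(u\in S\), and let \(t\in T\). Then \(\Delta_t(P'_t)=0\). At \(P'\), and at every \(P'_{t'}\) with \(t'\ne t\), the value of \(\Delta_t\) lies between \(0.9\,\xi W_t\) and \(2.2\,\xi W_t\).
\end{lemma}
\begin{proof}
Let \(a,b,c\) be the parameters of the points of \(t\). In each of the configurations those points are
\[
p=\gamma(a)-\sigma\xi\,(0,a^3),\qquad q=\gamma(b),\qquad r=\gamma(c)+\tau\xi\,(1/c,0),
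\]
with \(\sigma,\tau\in\{0,1\}\). Since \(u\) and \(w\) determine \(t\), the case \(\sigma=\tau=0\) occurs in \(P'_t\) and nowhere else.

As \(abc=1\), the ordinates of \(\gamma(a)\) and \(\gamma(b)\) differ by \((a-b)(a+b+c)\), and \(W_t=a^2/c=a^3b\). Expanding the determinant gives
\begin{align*}
\Delta(p,q,r)
&=\sigma\xi a^3(b-c)+\tau\xi\,\frac{(a-b)(a+b+c)}{c}-\sigma\tau\xi^2\frac{a^3}{c}\\
&=\xi W_t\left[\sigma\Bigl(1-\frac cb\Bigr)+\tau\Bigl(1-\frac ba\Bigr)\Bigl(1+\frac ba+\frac ca\Bigr)-\sigma\tau\xi a\right].
\end{align*}
Both \(b/a\) and \(c/b\) are at most \(1/10\). So the coefficient of \(\sigma\) lies in \([0.9,1]\), that of \(\tau\) lies in \([0.9,1.11]\), and the claim follows.
\end{proof}

\paragraph*{Correctness and Depth}
We prove Theorem~\ref{thm:lower}.
\begin{proof}
Let \(G\) be a finite set of polynomials of degree at most two. The zero polynomial separates nothing, so we may discard it. Call \(g\in G\) \emph{special} if it lies in the linear span of the \(\Delta_t\), \(t\in T\). We choose \(\lambda\), then a matrix \(A\), then \(\xi\).

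Write each special \(g\) as \(\sum_{t\in T}\kappa_t\Delta_t\). Among the triples \(t=(u,v,w)\) with \(\kappa_t\ne0\), let \(t(g)\) be the unique one that maximizes \(2u-w\). Choose \(\lambda\ge10\) such that, for every special \(g\),
\begin{equation}\label{eq:lambda}
\lambda\,|\kappa_{t(g)}|>6\sum_{t\in T}|\kappa_t|.
\end{equation}

This fixes \(P^0\). By Lemma~\ref{lem:orbit}, the rational function \(A\mapsto g(A\cdot P^0)\) is nonzero for each \(g\in G\) that is not special. Hence there are rational matrices \(A\), arbitrarily close to the identity, at which none of those functions vanishes. Choose one close enough that the factor in~\eqref{eq:projective} lies strictly between \(2/3\) and \(4/3\) for all triples of \(P^0\).

Put \(P=A\cdot P'\) and \(P_t=A\cdot P'_t\). As \(\xi\to0\), these configurations all converge to \(A\cdot P^0\). Choose a rational \(\xi>0\) small enough that Lemma~\ref{lem:areas} applies and that, in all of them,
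\begin{itemize}
\item every \(g\in G\) that is not special has the sign of \(g(A\cdot P^0)\);
\item every triple that is not collinear in \(P^0\) is still not collinear;
\item the factors in~\eqref{eq:projective} still lie between \(2/3\) and \(4/3\).
\end{itemize}

By Lemma~\ref{lem:areas}, the triple \(t\in T\) is collinear in \(P_t\), whereas
\[
\tfrac12\,\xi W_t\le\Delta_t\le3\,\xi W_t
\]
at \(P\) and at every other \(P_{t'}\). So \(P\) is a no-instance and each \(P_t\) is a yes-instance. All of them are rational.

A polynomial that is not special separates \(P\) from no \(P_t\). Let \(g\) be special, and evaluate it at \(P\) or at some \(P_t\) with \(t\ne t(g)\). Its term of index \(t(g)\) has the sign of \(\kappa_{t(g)}\) and absolute value at least \(\frac12\xi W_{t(g)}|\kappa_{t(g)}|\). The absolute values of its other terms add up to at most \(3\xi\lambda^{-1}W_{t(g)}\sum_t|\kappa_t|\), which is smaller by~\eqref{eq:lambda}. Hence \(g\) has the sign of \(\kappa_{t(g)}\) at all these inputs, and can separate \(P\) only from \(P_{t(g)}\).

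By Observation~\ref{obs:adversary}, the depth is at least \(|T|/3=\Omega(n^{1.84})\).
\end{proof}

\section{Linearithmic Depth}\label{sec:upper}

The adversary of the previous section picks scales too large for the tree to measure. We now show that it has no other way to win. A \emph{\(B\)-bit} number is a fraction whose numerator and denominator are at most \(2^B\) in absolute value.

\begin{theorem}\label{thm:bits}
For all \(n\ge3\) and \(B\ge1\), there is a quadratic decision tree of depth \(O(n\log(nB))\) that computes the order type of any \(n\) points with \(B\)-bit coordinates.
\end{theorem}

The labelings of the points \((i,i^2)\), \(1\le i\le n\), have \((n-1)!\) different order types. So the bound is optimal whenever \(2\log_2n\le B\le n^{O(1)}\).

An \emph{exponent query} names a triple \(t\) with \(\Delta_t(P)\ne0\) and returns the integer \(\lfloor\log_2|\Delta_t(P)|\rfloor\). It has infinitely many possible answers, and so lies outside the algebraic decision tree model.

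\begin{theorem}\label{thm:exponents}
The order type of any \(n\) points with real coordinates can be determined with \(O(n\log^2n)\) exponent queries and \(O(n\log^3n)\) sign tests of degree at most four.
\end{theorem}

We prove both theorems for an arbitrary family of polynomials. The only algebraic fact we need is that \(s\) polynomials of degree at most \(d\) in \(m\) real variables take at most
\begin{equation}\label{eq:warren}
(Csd)^m
\end{equation}
different sign vectors, for an absolute constant \(C\)~\cite{Wa68,PR93}.

\paragraph*{Idea}
We would like each test to rule out a constant fraction of the order types that remain possible. This is the strategy behind the decision trees of Fredman~\cite{Fr76}, Grigoriev~\cite{Gr00}, and Chan and Zheng~\cite{CZ22}. However, an order type does not predict the sign of a linear combination of determinants. We therefore use finer candidates, which give the value of every determinant up to a small relative error. There are still only \((nB)^{O(n)}\) of those. After a suitable scaling of the axes, a random hyperplane through or near their coordinatewise median splits them.

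\paragraph*{Splitting Boxes}
Let \(\delta=10^{-4}N^{-2}\). The \emph{box} of \(p\in\R^N\) is the set of all \(y\in\R^N\) with \(|y_i-p_i|\le\delta|p_i|\) for every \(i\). All its points have the same sign vector as \(p\).

\begin{lemma}\label{lem:boxes}
For every nonempty finite \(H\subset\R^N\), there is a decision tree of degree one and depth at most \(500\ln|H|+1\) that outputs \(\sign(y)\) for every \(y\) in the union of the boxes of the members of \(H\).
\end{lemma}
\begin{proof}
After each test, we delete from \(H\) the members whose box contains no point consistent with the answer. The input stays in the box of a remaining member. Define
\[
\mu(H)=\min_{s\in\{-,0,+\}^N}|\{\,p\in H:\sign(p)\ne s\,\}|
\qquad\text{and}\qquad
\Psi(H)=|H|\,\mu(H).
\]
Neither factor of \(\Psi\) increases under deletions. Initially \(\Psi\le|H|^2\), and when \(\mu=0\) we know the answer. So it suffices to find, when \(\mu>0\), a test after which \(\Psi\) has lost a \(1/250\) fraction of its value, whatever the answer. (Up to a constant factor, \(\Psi\) counts pairs of candidates with different answers, a potential also used in active learning~\cite{GKR10}.)

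Let \(c_i\) be a median of the \(i\)th coordinates: at most half of the members have \(p_i>c_i\), and at most half have \(p_i<c_i\). If \(c_i\ne0\), let \(w_i=|c_i|\). Otherwise, let \(w_i\) be positive and no larger than any nonzero \(|p_i|\), \(p\in H\). Define the affine map \(\phi\) by \(\phi_i(y)=(y_i-c_i)/w_i\). With \(\|\cdot\|\) the Euclidean norm, every \(p\in H\) satisfies
\begin{equation}\label{eq:far}
\sign(p)\ne\sign(c)\quad\Longrightarrow\quad\|\phi(p)\|\ge1.
\end{equation}

Let \(\rho=1/(40\sqrt N)\). Call \(p\in H\) \emph{central} if \(\|\phi(p)\|\le\rho\), and call \(r\in\R^N\) \emph{short} if \(\|r\|\le10\sqrt N\). Since \(|p_i|/w_i\le|\phi_i(p)|+1\), every \(y\) in the box of \(p\) has
\[
\|\phi(y)-\phi(p)\|\le\delta\bigl(\|\phi(p)\|+\sqrt N\bigr)\le41N\delta\max\{\rho,\|\phi(p)\|\}.
\]
Hence, for short \(r\),
\begin{equation}\label{eq:margin}
|\langle r,\phi(y)\rangle-\langle r,\phi(p)\rangle|<\tfrac1{20}\max\{\rho,\|\phi(p)\|\}.
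\end{equation}
A standard Gaussian vector is short with probability at least \(0.99\), by Markov's inequality. We distinguish two cases.

\medskip\noindent\emph{Case 1: at least \(|H|/28\) members are central.}
Let \(X\) be the set of members whose sign vector differs from that of \(c\). For \(p\in X\) and Gaussian \(r\), we have \(\langle r,\phi(p)\rangle\ge\|\phi(p)\|\) with probability more than \(0.158\). As \(0.158-0.01>1/7\), some short \(r\) satisfies this inequality for at least \(|X|/7\) members of \(X\).

We test the sign of \(\langle r,\phi(y)\rangle-1/2\). By~\eqref{eq:far} and~\eqref{eq:margin}, it is positive on the boxes of those members. It is negative on the boxes of the central members, where \(\langle r,\phi(y)\rangle\le1/4+\rho/20\).

A nonnegative answer thus deletes at least \(|H|/28\) members. A negative answer deletes at least \(|X|/7\) members of \(X\). If \(|X|\ge|H|/2\), this is at least \(|H|/14\) members. Otherwise \(\mu=|X|\), and \(\mu\) loses at least a seventh of its value.

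\medskip\noindent\emph{Case 2: fewer than \(|H|/28\) members are central.}
Let \(e(p)=0\) for central \(p\), and \(e(p)=\phi(p)/\|\phi(p)\|\) otherwise. Draw \(p\) and \(p'\) independently and uniformly from \(H\). Each coordinate \(e_i(p)\) is positive with probability at most \(1/2\), and negative with probability at most \(1/2\). Applying the Cauchy--Schwarz inequality to its positive part and to its negative part gives \((\E\,e_i(p))^2\le\frac12\E\,e_i(p)^2\). Therefore
\[
\E\,\langle e(p),e(p')\rangle=\|\E\,e(p)\|^2\le\tfrac12.
\]
The inner product is at least \(-1\), so it is at most \(3/4\) with probability at least \(1/7\). With probability at least \(1/7-2/28=1/14\), this happens and neither member is central.

Fix such a pair and let \(r\) be Gaussian. By rotational symmetry, as in~\cite{GW95}, the event \(\langle r,e(p)\rangle>0>\langle r,e(p')\rangle\) has probability at least \(\arccos(3/4)/(2\pi)>0.11\). A standard normal variable falls in a given interval of length \(1/20\) with probability less than \(0.02\). So, with probability at least \(0.06\), the vector \(r\) is short and
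\[
\langle r,e(p)\rangle\ge\tfrac1{20},\qquad\langle r,e(p')\rangle\le-\tfrac1{20}.
\]
As \(0.06/14>1/250\), some short \(r\) satisfies both inequalities for at least \(|H|^2/250\) pairs \((p,p')\). Each of the two inequalities then holds for at least \(|H|/250\) members.

We test the sign of \(\langle r,\phi(y)\rangle\). By~\eqref{eq:margin}, it is positive on the boxes of the first group and negative on those of the second. Every answer deletes one of the groups.
\end{proof}

\paragraph*{Bounded Precision}
Let \(f_1,\ldots,f_N\) be real polynomials of degree at most \(d\) in \(m\) variables, and write \(f=(f_1,\ldots,f_N)\). For \(B\ge1\), say that \(x\in\R^m\) has \emph{range \(B\)} if every \(f_i(x)\) either is zero or has absolute value in \([2^{-B},2^B]\).

\begin{lemma}\label{lem:range}
There is a decision tree of degree \(d\) and depth \(O(m\log(2dNB))\) that outputs \(\sign(f(x))\) for every \(x\) of range \(B\).
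\end{lemma}
\begin{proof}
Consider the polynomials \(f_i-\theta\), where the threshold \(\theta\) is \(0\) or \(\pm2^{-B}(1+\delta)^j\) with \(0\le j\le\lceil2B/\delta\rceil\). The largest threshold is at least \(2^B\), and there are \(O(N^3B)\) polynomials. By~\eqref{eq:warren}, their signs divide the inputs of range \(B\) into \((2dNB)^{O(m)}\) classes.

If \(x\) and \(x'\) are in the same class, then \(f_i(x)\) and \(f_i(x')\) either are equal or lie between two consecutive nonzero thresholds of the same sign. So \(f(x)\) is in the box of \(f(x')\). Let \(H\) contain \(f(x')\) for one input \(x'\) of each class, and run the tree of Lemma~\ref{lem:boxes} on \(y=f(x)\). Each test is an affine function of \(f(x)\), so it has degree at most \(d\) in \(x\).
\end{proof}

We prove Theorem~\ref{thm:bits}.
\begin{proof}
Apply Lemma~\ref{lem:range} to the \(\binom n3\) polynomials \(\Delta_t\), with \(m=2n\) and \(d=2\). With \(B\)-bit coordinates, a nonzero \(|\Delta_t(P)|\) lies between \(2^{-6B}\) and \(6\cdot2^{2B}\), so the input has range \(6B\).
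\end{proof}

Once the order type is known, no further access to the input is needed. Hence \(O(n\log(nB))\) quadratic tests also suffice to build the encodings of~\cite{CCILO18}, and to decide whether two \(B\)-bit configurations have isomorphic order types.

\paragraph*{Unbounded Precision}
With real inputs there are infinitely many candidates. We use exponent queries on an \(\varepsilon\)-net~\cite{HW87} to predict most of the values. The halving algorithm~\cite{Li88} then finds a large set on which the prediction can be verified.

\begin{lemma}\label{lem:exponents}
Let \(\Lambda=\log(2dN)\). For every \(x\in\R^m\), we can determine \(\sign(f(x))\) with \(O(m\Lambda^2)\) queries for \(\lfloor\log_2|f_i(x)|\rfloor\) and \(O(m\Lambda^3)\) sign tests of degree at most \(2d\).
\end{lemma}
\begin{proof}
We proceed in \(O(\Lambda)\) rounds. Each round finds the signs for at least half of the set \(R\) of indices that are still undecided. Let \(\eta=1/(2N)\) and
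\[
J(x,x')=\{\,i\in R:|f_i(x)-f_i(x')|\le\eta\,|f_i(x')|\,\}.
\]
Squaring the inequalities and applying~\eqref{eq:warren} in \(2m\) variables shows that these sets form a family \(\mathcal J\) of size \(2^{O(m\Lambda)}\).

A given set of size less than \(3|R|/4\) contains \(s\) independent random elements of \(R\) with probability less than \((3/4)^s\). By the union bound, there is a set \(Q\subseteq R\) of size \(O(m\Lambda)\) such that every member of \(\mathcal J\) containing \(Q\) has size at least \(3|R|/4\).

For each \(i\in Q\), we test the sign of \(f_i(x)\). If it is nonzero, one exponent query and \(O(\Lambda)\) bisection steps determine \(f_i(x)\) up to a factor \(1+\eta\). Fix any \(x'\) consistent with these answers, and put \(c_i=f_i(x')\). Then \(J=J(x,x')\) contains \(Q\), so \(|J|\ge3|R|/4\).

We keep a list of candidates for \(J\), which initially holds all members of \(\mathcal J\) of size at least \(3|R|/4\). Let \(I\) be the set of indices that belong to at least half of the candidates. By double counting, \(|I|\ge|R|/2\). We test whether
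\[
\sum_{i\in I,\ c_i=0}f_i(x)^2=0
\qquad\text{and}\qquad
\sum_{i\in I,\ c_i\ne0}\Bigl(\frac{f_i(x)}{c_i}-1\Bigr)^2<1.
\]
If both conditions hold, then \(f_i(x)\) has the sign of \(c_i\) for all \(i\in I\), and the round ends.

Otherwise we take a sum that violates its condition, split it into two halves, keep a half with the largest average, and repeat. After \(O(\Lambda)\) tests we reach a positive term of the first sum, or a term of the second sum that is at least \(1/N>\eta^2\). Its index is in \(I\) but not in \(J\). We delete the candidates that contain this index, which are at least half of the list, and recompute \(I\).

The set \(J\) is never deleted, so there are \(O(m\Lambda)\) such failures. A round therefore uses \(O(m\Lambda)\) exponent queries and \(O(m\Lambda^2)\) tests.
\end{proof}

Taking the \(\Delta_t\) for the \(f_i\) proves Theorem~\ref{thm:exponents}.

\section{Higher-Dimensional Configurations}\label{sec:higher}

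Fix \(k\ge3\). The \emph{chirotope} of \(n\) vectors in \(\R^k\) lists the signs of the determinants \(\det_t\) of their \(k\)-element subsets \(t\), taken in increasing order of labels. Points of \(\R^{k-1}\) correspond to vectors with first coordinate \(1\). Arbitrary vectors represent points or hyperplanes in homogeneous coordinates. We obtain the following results.

\begin{theorem}\label{thm:upper-k}
The chirotope of \(n\) vectors in \(\R^k\) with \(B\)-bit coordinates can be computed by a decision tree of degree \(k\) and depth \(O(n\log(nB))\). For real coordinates, \(O(n\log^2n)\) exponent queries and \(O(n\log^3n)\) tests of degree at most \(2k\) suffice. For points of \(\R^{k-1}\), the degrees drop to \(k-1\) and \(2k-2\).
\end{theorem}

\begin{theorem}\label{thm:lower-k}
Every deterministic or randomized decision tree of degree \(k+1\) that decides whether \(n\) vectors in \(\R^k\) contain \(k\) linearly dependent ones has depth \(\Omega(n^{k-1})\).
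\end{theorem}

Theorem~\ref{thm:upper-k} follows from Lemmas~\ref{lem:range} and~\ref{lem:exponents}, since \(B\)-bit inputs have range \(O(B)\). Theorem~\ref{thm:lower-k} matches the \(O(n^{k-1})\) determinant tests with which the dual arrangement can be constructed~\cite{EOS86,ESS93}. For \(k=3\), it says that finding three concurrent lines among \(n\) lines of the projective plane, each given by three coefficients, takes \(\Theta(n^2)\) tests of degree at most four.

\paragraph*{Idea}
Each vector can now be rescaled without changing the chirotope. This gives us \(n\) independent scales for free, so we no longer need Lemma~\ref{lem:scales}. When the scales are far apart, a test reduces to a polynomial that is homogeneous in each vector and involves at most \(k+1\) of them. A generic linear map then plays the role of the projective transformation.

\paragraph*{Construction}
We use Erickson's weird moment curve~\cite{Er99a}, \(\omega(s)=(1,s,\ldots,s^{k-2},s^k)\). Any \(k-1\) of its vectors are independent, and
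\begin{equation}\label{eq:weird}
\det(\omega(s_1),\ldots,\omega(s_k))=(s_1+\cdots+s_k)\prod_{i<j}(s_j-s_i).
\end{equation}
Let \(\sigma\) be the most frequent sum of a \(k\)-element subset of \(\{1,\ldots,n\}\), and let \(T\) be the family of subsets with that sum. Then \(|T|\ge\binom nk/(kn)=\Omega(n^{k-1})\). Put \(s_i=i-\sigma/k\) and \(V^0=(\omega(s_1),\ldots,\omega(s_n))\). The dependent \(k\)-element subsets of \(V^0\) are exactly the members of \(T\).

\begin{lemma}\label{lem:orbit-k}
Let \(n>k\), and let \(g\) be a nonzero polynomial that is homogeneous in each vector and involves at most \(k+1\) vectors. Then \(g=(\det_t)^e\,h\) for some \(t\in T\), some \(e\ge0\), and some polynomial \(h\) such that \(A\mapsto h(AV^0)\) is not identically zero on \(k\times k\) matrices.
\end{lemma}
\begin{proof}
Let \(J\) be a set of \(k+1\) labels containing those involved in \(g\). Two different \(k\)-element subsets of \(J\) have different sums, so \(J\) contains at most one \(t\in T\). The vectors of \(V^0\) labeled by \(J\) therefore span \(\R^k\), and have a unique linear dependency up to scaling. Its support is \(t\) if \(J\) contains some \(t\in T\), and is \(J\) otherwise.

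Two spanning \((k+1)\)-tuples whose dependencies have the same support differ by an invertible matrix and by nonzero scalings of the vectors. So a polynomial in these \(k+1\) vectors that is homogeneous in each, and vanishes at \(AV^0\) for all \(A\), vanishes on every spanning tuple with that support.

If the support is \(J\), those tuples are dense among all tuples, and we take \(e=0\) and \(h=g\).

If the support is \(t\), they are dense in the real hypersurface \(\det_t=0\). As \(\det_t\) is irreducible and changes sign, it divides every polynomial that vanishes on this hypersurface~\cite[Theorem~4.5.1]{BCR98}. Let \((\det_t)^e\) be the largest power dividing \(g\). The quotient \(h\) is homogeneous in each vector and not divisible by \(\det_t\), so it has the required property.
\end{proof}

\paragraph*{Correctness and Depth}
We prove Theorem~\ref{thm:lower-k}.
\begin{proof}
Let \(G\) be a finite set of nonzero polynomials of degree at most \(k+1\). Give weight \(\sum_ie_i(k+2)^i\) to a monomial that has degree \(e_i\) in the \(i\)th vector. The weight determines all the \(e_i\). For \(g\in G\), let \(g^*\) be the sum of its terms of largest weight. It is homogeneous in each vector and involves at most \(k+1\) vectors, so Lemma~\ref{lem:orbit-k} gives \(g^*=(\det_{t(g)})^{e(g)}h_g\). Choose an invertible \(A\) such that \(h_g(AV^0)\ne0\) for all \(g\in G\).

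For \(0<\xi<1/k\), let \(V\) consist of the vectors \(A\,\omega(s_i+\xi)\). For \(t\in T\), let \(V_t\) agree with \(V\), except that its \(i\)th vector is \(A\,\omega(s_i)\) for \(i\in t\). Any \(k\) of the \(s_i\) add up to an integer, so by~\eqref{eq:weird} no \(k\) vectors of \(V\) are dependent. For \(t\in T\), the determinant \(\det_t\) vanishes at \(V_t\), and has the sign of \(\det A\) at \(V\) and at every other \(V_{t'}\).

Choose \(\xi\) small enough that each \(h_g\) has the same nonzero sign at all these configurations. Then \(g^*\) has the same nonzero sign at \(V\) and at every \(V_t\) with \(t\ne t(g)\).

Finally, multiply the \(i\)th vector of every configuration by \(\lambda^{(k+2)^i}\). This preserves the chirotopes. For large \(\lambda\), each \(g\) takes the sign of \(g^*\) at those configurations where \(g^*\) is nonzero. So \(g\) can separate \(V\) only from \(V_{t(g)}\), and Observation~\ref{obs:adversary} gives depth at least \(|T|/3\).
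\end{proof}

\section{Conclusion}

With quadratic tests, sorting points in the plane takes \(\Theta(n\log n)\) steps when the coordinates have polynomially many bits, and between \(\Omega(n^{1.84})\) and \(O(n^2)\) steps when they are arbitrary reals. The first bound agrees with the \(\Theta(n\log n)\) bits needed to describe an order type. The second shows that such a description can be much more expensive to compute than to store.

Two gaps remain. The first is the exponent. The constant in Lemma~\ref{lem:scales} can probably be improved, but not to \(2\): the sums-differences exponent for three slopes and any fixed rational fourth slope is smaller than \(2\)~\cite{Ta25}. A quadratic lower bound in Cartesian coordinates would need a different construction.

The second gap is the degree. Tests of higher degree can multiply an area by other small quantities before comparing it with another area, and our separation of scales does not withstand this. Whether GPT on real inputs has trees of constant degree and depth \(O(n^{2-\varepsilon})\) is left open. By Theorem~\ref{thm:exponents}, the only thing such a tree lacks is the orders of magnitude of \(O(n\log^2n)\) triangles.

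\end{document}
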